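\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rt}{^{\rightarrow}}
\newcommand{\lt}{^{\leftarrow}}
\newcommand{\up}{^{\uparrow}}
\newcommand{\dn}{^{\downarrow}}

\begin{document}
\title{\bf The Hydrodynamic Limit of Domino Shuffling with Ergodic Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that domino shuffling has a deterministic hydrodynamic limit for every
stationary ergodic field of edge weights with integrable logarithms, in
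particular for periodic weights and for i.i.d.\ weights. The proof rests on an
exact minimax formula, valid for arbitrary weights, that expresses the height
after $n$ shuffles through a random tiling of the Aztec diamond of order $n$.

\bigskip\noindent\textbf{Keywords:} domino shuffling, urban renewal, Aztec
diamonds, height functions, random environment, Hamilton--Jacobi equations.
\end{abstract}

\section{Introduction}

In 1992, Elkies, Kuperberg, Larsen and Propp \cite{EKLP} introduced domino
shuffling in order to count the tilings of the Aztec diamond. Propp \cite{Propp}
extended it to arbitrary edge weights by viewing each step as an urban renewal
at half of the faces of the lattice. Run on the whole plane, the algorithm is a
random growth process for a surface, and one asks whether the rescaled surface
follows a deterministic equation. In 2018, Zhang \cite{Zhang} proved that it does
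when the weights are homogeneous, and stated the expectation that the same holds
for more general periodic dimer models. For periodic weights on the square
lattice, Chhita and Toninelli \cite{CT1,CT2} analyzed the process started from a
translation-invariant Gibbs measure, and related its speed to the limit shape of
the Aztec diamond. For random weights, the Aztec diamond has been studied in
special solvable cases \cite{BPZ,DVP}, but we know of no hydrodynamic limit for
the growth process.

In this paper we establish the hydrodynamic limit for all stationary ergodic
weights with integrable logarithms. The process is defined in the next three
paragraphs.

Let $V_t$ be the set of sites $x\in\Z^2$ with $x_1+x_2\equiv t\pmod 2$. A
\textit{height function at time $t$} is a map $h:\Z^2\to\Z$ such that, for all
neighbors $x\in V_t$ and $y\notin V_t$,
\begin{equation}\label{height}
h(x)-h(y)\in\begin{cases}\{1,-3\}&\text{if the edge $xy$ is horizontal,}\\
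\{-1,3\}&\text{if the edge $xy$ is vertical.}\end{cases}
\end{equation}
An edge across which $h$ changes by $\pm3$ is called \textit{covered}. Each unit
square has exactly one covered side, and erasing the covered edges leaves a
domino tiling. This is Thurston's correspondence \cite{Thurston}.

Let $w_0$ be an assignment of positive weights to the edges of $\Z^2$. The weights
$w_{t+1}$ are obtained from $w_t$ as follows. For $x\in V_{t+1}$, let $a,b,c,d$ be
the weights $w_t$ of the edges leaving $x$ to the right, to the left, upward and
downward, and let $\Delta=ab+cd$. The new weights of these four edges are
$b/\Delta$, $a/\Delta$, $d/\Delta$, $c/\Delta$, respectively.

Given a height function $h_t$ at time $t$, we let $h_{t+1}=h_t$ on $V_t$. For
$x\in V_{t+1}$, write $h\rt,h\lt,h\up,h\dn$ for the values of $h_t$ at the four
neighbors of $x$, and set
\begin{equation}\label{rule}
h_{t+1}(x)=\begin{cases}
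\min\{h\rt+1,\ h\lt+1,\ h\up+3,\ h\dn+3\}&\text{if }U_t(x)\le cd/\Delta,\\
\max\{h\rt-3,\ h\lt-3,\ h\up-1,\ h\dn-1\}&\text{otherwise.}\end{cases}
\end{equation}
The \textit{coins} $U_t(x)$ are independent, uniform on $[0,1]$, and independent
of the weights and of the initial condition. The process $(h_t)_{t\ge0}$ is
\textit{domino shuffling}.

We call a random field $w_0$ \textit{ergodic} if its law is invariant and ergodic
under translations by $V_0$, and $\E|\log w_0(e)|<\infty$ for every edge $e$. A
periodic field, translated by a uniformly random element of $V_0$ modulo its
periods, is ergodic. So are i.i.d.\ fields with integrable logarithms.

\begin{rmk}
The weights are random only at time $0$, and afterwards they evolve by a
nonlinear recurrence. In general the law of $w_t$ changes with $t$, and we have
no bounds on $w_t$ that are uniform in $t$. The environment is therefore not
stationary in time, and the usual subadditive arguments do not produce a speed.
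\end{rmk}

Write $|x|_1=|x_1|+|x_2|$. Let $B_n$ and $S_n$ be the sets of sites with
$|x|_1\le n$ and $|x|_1=n$, and let $\Diamond=\{x\in\R^2:|x|_1\le1\}$. A random
height function at time $t$ is \textit{Gibbs in} a finite set $A$ if, given its
values outside $A$, its law is proportional to the product of the weights $w_t$
of the covered edges that have an endpoint in $A$. When $S_n\subset V_t$, an
\textit{Aztec height function of order $n$} is one that equals $|x_2|-|x_1|$ on
$S_n$ and is Gibbs in $B_{n-1}$. Inside $B_n$, it describes a weighted random
tiling of the Aztec diamond of order $n$. For ergodic weights, the rescaled Aztec
height functions at time $0$ converge to a deterministic function $\g$ on
$\Diamond$ (Proposition \ref{shape}). For $\rho\in\R^2$ we define
\begin{equation}\label{speed}
v(\rho)=\sup_{\gamma}\ \min_{x\in\gamma}\ \big(\rho\cdot x-\g(x)\big),
\end{equation}
where $\gamma$ ranges over the continuous paths in $\Diamond$ from $(-1,0)$ to
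$(1,0)$. The function $v$ is clearly Lipschitz.

Our main result is the following. Probabilities refer to the joint law of the
weights, the initial condition and the coins.

\begin{thm}\label{main}
Let $w_0$ be ergodic. Let $h^N_0$ be height functions at time $0$ such that
$N^{-1}h^N_0(\lfloor Nx\rfloor)$ converges in probability, uniformly on compact
sets, to a deterministic function $u_0(x)$. Then
\[
N^{-1}h^N_{\lfloor Nt\rfloor}(\lfloor Nx\rfloor)\longrightarrow u(x,t)
\]
in probability, uniformly on compact subsets of $\R^2\times[0,\infty)$, where $u$
is the unique Lipschitz viscosity solution of
\begin{equation}\label{HJ}
\partial_tu=v(\nabla u),\qquad u(\cdot,0)=u_0.
\end{equation}
\end{thm}

No smoothness of $u$ is assumed, so the theorem holds after shocks have formed.
Already for uniform weights $v$ is neither convex nor concave \cite{Zhang}, and
nonconvex Hamilton--Jacobi equations in ergodic media can fail to homogenize
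\cite{Ziliotto}. For periodic weights, Theorem \ref{main} confirms Zhang's
expectation on the square lattice. In that case the estimates of \cite{CT2} could
also supply the planar solutions that we need in Section \ref{secmain}, but they
depend on periodicity. We do not treat shuffles on other lattices.

What replaces periodicity is an exact identity. A \textit{king path} is a sequence
of sites in which consecutive terms are horizontal, vertical or diagonal
neighbors.

\begin{thm}\label{minimax}
Let $w_0$ be arbitrary positive weights, and let $n$ be even. Assume that $h_0$ is
Gibbs in $B_{n-1}$, and that $g_0$ is an independent Aztec height function of
order $n$ at time $0$. Then $h_n(0)$ has the same law as
\begin{equation}\label{formula}
\max_{\gamma}\ \min_{x\in\gamma}\ \big(h_0(x)-g_0(x)\big),
\end{equation}
where $\gamma$ ranges over the king paths in $B_n$ from $(-n,0)$ to $(n,0)$.
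\end{thm}

The point is that \eqref{formula} involves only the weights at time $0$. It is a
discrete, random counterpart of the minimax formulas of Chaperon and Sikorav for
nonconvex Hamilton--Jacobi equations (see \cite{Chaperon}). The local mechanism
behind it, that urban renewal respects the connections of the double-dimer model,
is known (see e.g.\ \cite{KP}).

We prove Theorem \ref{minimax} in Section \ref{secminimax}. Section
\ref{secshape} contains the limit shape statement that we need at time $0$. It is
an auxiliary result, obtained by adapting the variational principle of Cohn,
Kenyon and Propp \cite{CKP} and using a theorem of Kenyon, Okounkov and Sheffield
\cite{KOS}. Theorem \ref{main} is proved in Section \ref{secmain}.

\section{Preliminaries}

We write $\|x\|=\max(|x_1|,|x_2|)$ and $\cP=\{\rho\in\R^2:|\rho|_1\le2\}$. A slope
$\rho$ is \textit{interior} if $|\rho|_1<2$. A \textit{profile} on a convex subset
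of $\R^2$ is a function with $|f(x)-f(y)|\le2\|x-y\|$. Its gradient lies in $\cP$
almost everywhere.

Height functions on a subset of $\Z^2$ are defined by imposing \eqref{height} on
the edges inside the subset. Any two height functions on $\Z^2$ at the same time
differ by a constant modulo $4$. A function on $A\subset\Z^2$ is
\textit{compatible} if it is congruent modulo $4$ to the restriction of one of
them. The first lemma collects standard facts.

\begin{lem}[see \cite{Thurston,CKP}]\label{ext}
(a) A height function on $\Z^2$ or on a square satisfies
$|h(x)-h(y)|\le2\|x-y\|+1$.

(b) A compatible function on a nonempty set $A$ that satisfies this inequality
extends to a height function on $\Z^2$, and there is a largest such extension.

(c) Every profile on $\R^2$ is within distance $5$ of a height function.
\end{lem}

Indeed, let $d(x,y)$ be the largest possible value of $h(y)-h(x)$. It differs from
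$2\|x-y\|$ by at most $1$, and the extension in (b) is
$y\mapsto\min_{x\in A}(h(x)+d(x,y))$. For (c), round the profile down to a
compatible function and apply the same formula.

Fix $x\in V_{t+1}$. The four neighboring values $h\rt,h\up,h\lt,h\dn$ are
\textit{admissible} if cyclically consecutive ones differ by $\pm2$. The values of
any height function have this property. An \textit{old filling} (resp., a
\textit{new filling}) is a value at $x$ that satisfies \eqref{height} at time $t$
(resp., $t+1$) on the four edges at $x$. Its weight is the product of the weights
$w_t$ (resp., $w_{t+1}$) of the covered edges at $x$. The next lemma is the urban
renewal of Kuperberg and Propp, written in terms of heights.

\begin{lem}[Spider Lemma, \cite{Propp}]\label{spider}
Up to an additive constant there are six admissible quadruples. Their fillings
are as follows.

Type I: $h\up=h\dn=h\rt+2=h\lt+2$. The old fillings are $h\rt-1$ and $h\rt+3$, of
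weights $cd$ and $ab$. The new filling is $h\rt+1$, of weight $1$.

Type II: $h\up=h\dn=h\rt-2=h\lt-2$. The old filling is $h\rt-1$, of weight $1$. The
new fillings are $h\rt+1$ and $h\rt-3$, of weights $cd/\Delta^2$ and
$ab/\Delta^2$.

Type III: the other four quadruples. There is one old filling, which covers one
edge, and one new filling, which covers the opposite edge.

In all cases the total old weight is $\Delta$ times the total new weight, and
\eqref{rule} selects a new filling with probability proportional to its weight.
\end{lem}

The rule \eqref{rule} is increasing in the four neighboring values, and it
commutes with the addition of constants. This gives the following lemma.

\begin{lem}[Comparison Lemma]\label{compare}
Let $h$ and $k$ be shuffled with the same weights and coins, and let $C\in\R$. If
$h_t\le k_t+C$ on $y+B_r$, then $h_{t+r}(y)\le k_{t+r}(y)+C$.
\end{lem}

For even $m$, consider the $m\times m$ torus with positive edge weights. Its
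tilings correspond to the height functions with $h(x+me_i)=h(x)+m\rho_i$ for
$i=1,2$. The \textit{slope} $\rho=\rho(h)$ lies in $\cP\cap\frac4m\Z^2$. For
$\beta\in\R^2$, let $T_m(\beta)$ be the sum over all tilings of the weight
multiplied by $\exp(m^2\beta\cdot\rho(h))$.

\begin{lem}[Kenyon--Okounkov--Sheffield \cite{KOS}]\label{KOS}
There are absolute constants $C,c_0>0$ with the following property. For all even
$m$ and all positive weights, there is a convex function $R_m$ on $\R^2$ with
$|R_m-m^{-2}\log T_m|\le C/m$, whose Legendre transform is smooth and has Hessian
determinant $c_0$ at all but finitely many interior points of $\cP$.
\end{lem}

Here $R_m(\beta)=m^{-2}F(4m\beta)$, where $F$ is the Ronkin function of the
characteristic polynomial, normalized so that a tiling has exponent $m\rho/4$. The
coefficients of this polynomial are, up to sign, the total weights of the tilings
of each slope \cite[Section 3]{KOS}, and its degree is $O(m)$. The first assertion
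thus follows from Mahler's inequalities \cite{Mahler}. The second is the
Monge--Amp\`ere equation $\det D^2\sigma=\pi^2$ for the surface tension
\cite[Section 5]{KOS}. The factors of $m$ cancel under the rescaling.

Finally, a continuous function $u$ is a \textit{viscosity solution} of
$\partial_tu=v(\nabla u)$ if, for every smooth $\varphi$, we have
$\partial_t\varphi\le v(\nabla\varphi)$ at the local maxima of $u-\varphi$ with
$t>0$, and $\partial_t\varphi\ge v(\nabla\varphi)$ at the local minima with $t>0$.

\begin{lem}[Ishii \cite{Ishii}]\label{unique}
If $v$ and $u_0$ are Lipschitz, then \eqref{HJ} has at most one Lipschitz
viscosity solution on $\R^2\times[0,\infty)$.
\end{lem}

\section{Proof of Theorem \ref{minimax}}\label{secminimax}

We first record how one shuffle acts on Gibbs and Aztec height functions.

\begin{lem}\label{gibbs}
Assume that $r\ge1$ and $S_r\subset V_t$.

(a) If $h_t$ is Gibbs in $B_{r-1}$, then so is $h_{t+1}$.

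(b) If $g_t$ is an Aztec height function of order $r$, then $g_{t+1}$ is an Aztec
height function of order $r-1$, and it still equals $|x_2|-|x_1|$ on $S_r$.
\end{lem}

\begin{proof}
(a) Condition on the values of $h_t$ outside $B_{r-1}$. Every edge with an endpoint
in $B_{r-1}$ has exactly one endpoint in $B_{r-1}\cap V_{t+1}$. An assignment of
values on $B_{r-1}\cap V_t$ can be completed at time $t$ if and only if it is
admissible around each site of $B_{r-1}\cap V_{t+1}$, and the same is true at time
$t+1$. Its probability is proportional to the product of the total old weights of
these sites. By Lemma \ref{spider}, it is also proportional to the product of
their total new weights, and the new fillings are then chosen proportionally to
their weights. The new values outside $B_{r-1}$ depend only on values outside
$B_{r-1}$ and on independent coins. Hence $h_{t+1}$ is Gibbs in $B_{r-1}$.

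(b) Let $x\in S_{r-1}$ and $z=|x_2|-|x_1|$. The site $x$ has a horizontal neighbor in
$S_r$ of height $z-1$, and a vertical neighbor in $S_r$ of height $z+1$. By
\eqref{height}, $g_{t+1}(x)\in\{z,z-4\}\cap\{z,z+4\}$, so $g_{t+1}(x)=z$. The values
on $S_r$ are not updated, and part (a) does the rest.
\end{proof}

Let $D$ be the difference of two height functions at the same time. Its values are
all congruent modulo $4$, and they change by at most $4$ along each step of a king
path. Each unit square has at most two sides across which $D$ changes, namely the
covered sides of the two height functions. Therefore:
\begin{equation}\label{nosaddle}
\begin{minipage}{0.82\textwidth}
if $D\ge k$ (resp., $D\le k$) at two opposite corners of a unit square, then the
same inequality holds at a third corner.
\end{minipage}
\end{equation}
Define
\[
M^-_r(D)=\max_\gamma\min_{x\in\gamma}D(x),\qquad
M^+_r(D)=\min_{\gamma'}\max_{x\in\gamma'}D(x),
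\]
where $\gamma$ ranges over the king paths in $B_r$ from $(-r,0)$ to $(r,0)$, and
$\gamma'$ over those from $(0,-r)$ to $(0,r)$. Two such paths either share a site
or use the two diagonals of a unit square. By \eqref{nosaddle}, in both cases
$\min_\gamma D\le\max_{\gamma'}D$. Thus
\begin{equation}\label{cross}
M^-_r(D)\le M^+_r(D).
\end{equation}

\medskip
\textbf{Outline of the proof:}
\begin{itemize}
\item We shuffle $h_0$ and $g_0$ with independent coins, and show that a shuffle
does not change the laws of $M^\pm_r$.
\item We follow the Aztec diamond as it shrinks to a point, and compare $M^\pm_r$
with $M^\pm_{r-1}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{minimax}]
Let $D_t=h_t-g_t$. Fix $0\le t<n$ and put $r=n-t$, so that $S_r\subset V_t$. By
Lemma \ref{gibbs}, $h_t$ is Gibbs in $B_{r-1}$, and $g_t$ is an independent Aztec
height function of order $r$.

\medskip
STEP 1. \textit{$M^-_r(D_t)$ and $M^-_r(D_{t+1})$ have the same law, and so do
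$M^+_r(D_t)$ and $M^+_r(D_{t+1})$.}

Condition on the values of $h_t$ and $g_t$ on $V_t$. They are the same at times $t$
and $t+1$. Call the sites of $B_r\setminus V_t$ \textit{centers}. They lie in
$B_{r-1}$, so their neighbors lie in $B_r$. At each of the two times, the values of
$h$ and $g$ at the centers are all independent, with probabilities proportional to
the weights of the fillings. A center is \textit{critical} if
$D\rt=D\lt\ne D\up=D\dn$.

Let $D$ be either $D_t$ or $D_{t+1}$. We claim that $M_r^-(D)\ge k$ if and only if
$(-r,0)$ is joined to $(r,0)$ by a sequence of sites of $B_r\cap V_t$ with $D\ge k$,
in which consecutive terms are either diagonal neighbors or opposite neighbors of
a critical center with $D\ge k$.

Such a sequence clearly gives a king path on which $D\ge k$. Conversely, take a
king path on which $D\ge k$. By \eqref{nosaddle}, a diagonal step between two
centers can be rerouted through a site of $V_t$. After this, each visit to a center
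$x$ is preceded and followed by neighbors $y,z$ of $x$. If $y$ and $z$ are equal or
diagonal neighbors, we delete $x$. If they are opposite and a third neighbor of $x$
has $D\ge k$, we pass through that neighbor instead. In the remaining case $D\ge k$
at $y$ and $z$, and $D<k$ at the other two neighbors. Since diagonal neighbors
differ by at most $4$, the center $x$ is then critical. This proves the claim.

So $M^-_r(D)$ is a fixed function of the values of $D$ on $V_t$ and at the critical
centers. The same argument applies to $M^+_r(D)$. It remains to compare the laws of
$D_t(x)$ and $D_{t+1}(x)$ at a critical center $x$.

\quad\textit{Case 1. $D\up=D\rt-4$.} Then $h$ is of type II and $g$ is of type I at
$x$. At time $t$ we have $h_t(x)=h\rt-1$, while $g_t(x)$ is $g\rt-1$ with
probability $cd/\Delta$, and $g\rt+3$ otherwise. At time $t+1$ we have
$g_{t+1}(x)=g\rt+1$, while $h_{t+1}(x)$ is $h\rt+1$ with probability $cd/\Delta$, and
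$h\rt-3$ otherwise. At both times, $D(x)$ equals $D\rt$ with probability
$cd/\Delta$, and $D\rt-4$ otherwise.

\quad\textit{Case 2. $D\up=D\rt+4$.} This is Case 1 with $h$ and $g$ interchanged.

\medskip
STEP 2. \textit{Shrinking the diamond.}

The site $x=(r-1,0)$ lies in $V_{t+1}$, and $y=(r,0)$ lies in $V_t$. We have
$h_{t+1}(x)-h_{t+1}(y)\le1$ by \eqref{height}, and $g_{t+1}(x)-g_{t+1}(y)=1$ by
Lemma \ref{gibbs}(b). Hence $D_{t+1}(x)\le D_{t+1}(y)$, and the same holds at the
left corner. Extending paths by one step at each end gives
\[M^-_{r-1}(D_{t+1})\le M^-_r(D_{t+1}).\]
For $x=(0,\pm(r-1))$ and $y=(0,\pm r)$, we have $h_{t+1}(x)-h_{t+1}(y)\ge-1$ and
$g_{t+1}(x)-g_{t+1}(y)=-1$. Hence $D_{t+1}(x)\ge D_{t+1}(y)$, and
\[M^+_{r-1}(D_{t+1})\ge M^+_r(D_{t+1}).\]

\medskip
STEP 3. \textit{Conclusion.}

Since $g_n(0)=0$, we have $M^\pm_0(D_n)=h_n(0)$. Write $\preceq$ for stochastic
domination. Applying Steps 1 and 2 for $t=0,\dots,n-1$, and then \eqref{cross}, we
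obtain
\[
M^+_n(D_0)\preceq h_n(0)\preceq M^-_n(D_0)\le M^+_n(D_0).
\]
All these variables therefore have the same law, and $M^-_n(D_0)$ is
\eqref{formula}.
\end{proof}

\section{Limit shapes at time zero}\label{secshape}

In this section all height functions are at time $0$, and $w=w_0$ is ergodic. We
write ``whp'' for ``with probability tending to $1$''.

\begin{prop}\label{shape}
Let $f_*$ be either $x_2^2-x_1^2$, or $\rho\cdot x$ for an interior slope $\rho$. For
even $N$, let $h^N$ be Gibbs in $B_{N-1}$, with deterministic values on $S_N$ that
are within $5$ of $Nf_*(x/N)$. Then there is a deterministic profile $f$ on
$\Diamond$ such that
\[\max_{x\in B_N}\big|N^{-1}h^N(x)-f(x/N)\big|\to0\quad\text{in probability.}\]
If $f_*=\rho\cdot x$, then $f=f_*$.
\end{prop}

On $S_N$ we have $(x_2^2-x_1^2)/N=|x_2|-|x_1|$. So the first choice of $f_*$ covers
the Aztec height functions, and $\g$ is defined as the corresponding profile $f$.

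For a finite set $F$ of edges, put $\xi(F)=\sum_{e\in F}(1+|\log w(e)|)$. An edge is
either covered or not, so disregarding the edges of $F$ changes the logarithm of a
total weight by at most $\xi(F)$. By the mean ergodic theorem there is a constant
$K$ such that, for every finite union $A$ of polygons,
\begin{equation}\label{xi}
N^{-2}\,\xi(\text{edges in }NA)\to K\operatorname{area}(A)\quad\text{in }L^1.
\end{equation}

Let $Q_m=[0,m]^2\cap\Z^2$. By a \textit{square} we mean a translate $Q$ of some $Q_m$
by an element of $V_0$. Let $Z_Q(\rho,a)$ be the total weight of the height
functions $h$ on $Q$, taken up to constants, for which $h(x)-\rho\cdot x$ has
oscillation at most $a$ on the boundary $\partial Q$. If $\rho\in\cP$ and $a\ge10$,
then $Z_Q(\rho,a)>0$ by Lemma \ref{ext}(c), and $|\log Z_Q(\rho,a)|$ is at most the
value of $\xi$ on the edges of $Q$.

\begin{lem}[Gluing Lemma]\label{glue}
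Let $A$ be a possibly empty set of sites, and let $Q^1,Q^2,\dots$ be squares at
distance at least $r$ from $A$ and from each other. Let $f$ be a function with
$|f(x)-f(y)|\le(2-\eta)\|x-y\|$ whenever $x$ lies in one of the squares and $y$ lies
in $A$ or in another square. Let $h$ be a height function with $|h-f|\le a$ on $A$.
Let $h^i$ be height functions on the $Q^i$ such that $h^i-f$ has oscillation at most
$a$ on $\partial Q^i$. If $\eta r\ge2a+8$, then some height function on $\Z^2$ equals
$h$ on $A$, and equals $h^i$ up to a constant on each $Q^i$.
\end{lem}

\begin{proof}
Shift each $h^i$ so that the combined function is compatible and $|h^i-f|\le a+4$ on
$\partial Q^i$. The inequality of Lemma \ref{ext}(a) then holds on the union of $A$
and the boundaries $\partial Q^i$. Extend from this union by Lemma \ref{ext}(b), and
put $h^i$ back inside each square.
\end{proof}

The next lemma is an instance of Sheffield's cluster swapping \cite{Sheffield}.

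\begin{lem}\label{mid}
If $Q$ has side $m$, then
$Z_Q(\rho,a)\,Z_Q(\rho',a)\le3^{4m}\,Z_Q\big(\tfrac{\rho+\rho'}2,a+2\big)^2$.
\end{lem}

\begin{proof}
Let $h,h'$ be counted on the left, normalized to agree at a corner, and put
$D=(h-h')/4$. In each unit square, $D$ jumps across either no side or two sides.
Joining the midpoints of these sides gives disjoint curves. Each is a loop or an
arc with both ends on $\partial Q$, and $D$ is constant along each side of each
curve. Let $\overline D\in\{0,1\}$ be the parity of $D$. Let $D'$ vanish at the
corner, and have the increments of $\overline D$ across the arcs and those of $D$ on
all other edges. These increments sum to zero around each unit square, so $D'$ is
well defined. It equals $\overline D$ on $\partial Q$.

On each edge, the functions $(h+h')/2\pm2D'$ have the increments of $h$ and $h'$ in
some order. So they are height functions with the same product of weights, and both
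are counted by $Z_Q(\frac{\rho+\rho'}2,a+2)$. Together with the $4m$ increments of $D$
along $\partial Q$, they determine $h$ and $h'$.
\end{proof}

\begin{lem}\label{local}
There is a continuous concave function $\psi$ on $\cP$ such that the following hold
as $m\to\infty$.

(a) For every interior $\rho$, $m^{-2}\log Z_{Q_m}(\rho,10)\to\psi(\rho)$ in $L^1$.

(b) For every $\eps>0$ there is $\delta>0$ such that, for each $\rho\in\cP$, whp
$m^{-2}\log Z_{Q_m}(\rho,\delta m)\le\psi(\rho)+\eps$.
\end{lem}

\begin{proof}
(a) Let $\eta=2-|\rho|_1$ and $X_m=m^{-2}\log Z_{Q_m}(\rho,10)$, and define
$\psi(\rho)=\limsup_m\E X_m$. Given $m$, let $r$ be the least integer with
$\eta r\ge28$ and $m+r$ even. Fix a coset of $(m+r)\Z^2$ in $V_0$. For large $M$, take
the squares $y+Q_m$, with $y$ in this coset, that lie in $Q_M$ at distance at least
$r$ from its boundary. Apply Lemma \ref{glue} with $A=\partial Q_M$ and
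$f=\rho\cdot x$. This gives
\[
\log Z_{Q_M}(\rho,10)\ge\sum_y\log Z_{y+Q_m}(\rho,10)-\xi(F),
\]
where $F$ is the set of the remaining edges of $Q_M$. Average over the cosets and
apply the mean ergodic theorem. We find
\[
\limsup_M\E\big(\psi(\rho)-X_M\big)_+\le
\Big|\psi(\rho)-\tfrac{m^2}{(m+r)^2}\E X_m\Big|+O(r/m).
\]
The right side tends to $0$ along a suitable sequence of values of $m$. Since
$\limsup_M\E X_M=\psi(\rho)$, it follows that $X_M\to\psi(\rho)$ in $L^1$.

(b) We first allow $\delta$ to depend on $\rho$. If $\rho$ is interior, glue the single
square $Q_m$ into a concentric square $Q'$, leaving a gap of width
$O(\delta m/\eta)$. This gives
$\log Z_{Q_m}(\rho,\delta m)\le\log Z_{Q'}(\rho,10)+\xi(F)$, where $F$ is the set of
edges of the gap. The bound follows from (a) and \eqref{xi}.

Lemma \ref{mid} now shows that $\psi$ is midpoint concave on the interior of $\cP$. It
is bounded, so it is concave. Its radial limits extend it to an upper semicontinuous
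concave function on $\cP$, which is continuous because $\cP$ is a polygon
\cite[Theorem 10.2]{Rock}.

If $\rho\in\partial\cP$, apply Lemma \ref{mid} to $\rho$ and $(1-2\theta)\rho$, where
$\theta>0$ is small. For small $\delta$, whp
\[
m^{-2}\log Z_{Q_m}(\rho,\delta m)\le
2\psi\big((1-\theta)\rho\big)-\psi\big((1-2\theta)\rho\big)+\eps/2\le\psi(\rho)+\eps.
\]
Finally, $Z_{Q_m}(\rho',\delta m/2)\le Z_{Q_m}(\rho,\delta m)$ when
$|\rho-\rho'|_1\le\delta/2$. By compactness of $\cP$ and continuity of $\psi$, one
$\delta$ serves for all $\rho$.
\end{proof}

Let $\Omega$ be $\Diamond$ or $[0,1]^2$. For a profile $f$ on $\Omega$, put
$\cE(f)=\int_\Omega\psi(\nabla f)$. This functional is concave, and it is upper
semicontinuous for uniform convergence. Consider a square grid of mesh $\lambda$. For
a cell $C\subset\Omega$, let $\rho_C$ be the mean of $\nabla f$ over $C$. Call $C$
\textit{$\delta$-good} if $f(x)-\rho_C\cdot x$ has oscillation at most $\delta\lambda$
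on $C$. As in \cite{CKP}, the theorems of Rademacher and Lebesgue show that for fixed
$\delta$ and $\lambda\to0$,
\begin{equation}\label{good}
\sum_{C\text{ good}}\lambda^2\to\operatorname{area}(\Omega),\qquad
\sum_{C\text{ good}}\lambda^2\psi(\rho_C)\to\cE(f).
\end{equation}

\begin{lem}\label{upper}
For every profile $f$ on $\Omega$ and every $\eps>0$, there is $\tau>0$ with the
following property. Whp, the height functions $h$ on $N\Omega\cap\Z^2$, taken up to
constants, for which $h(x)-Nf(x/N)$ has oscillation at most $\tau N$ have total
weight at most $\exp\big(N^2(\cE(f)+\eps)\big)$.
\end{lem}

\begin{proof}
Take $\delta$ from Lemma \ref{local}(b), for a small multiple of $\eps$. Take $\lambda$
small, and put $\tau=\delta\lambda/4$. For each $(\delta/2)$-good cell $C$, choose a
square $Q\subset NC$ of side $m=\lambda N-O(1)$, these squares being disjoint. For
large $N$, the restriction of $h$ to $Q$ is counted by $Z_Q(\rho_C,\delta m)$. Multiply
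the bounds of Lemma \ref{local}(b) over the finitely many cells, and use \eqref{xi}
and \eqref{good} for the remaining edges.
\end{proof}

Uniqueness of the limit shape will follow from the next lemma. Its second step is a
form of a classical argument for the planar Monge--Amp\`ere equation, due to
Aleksandrov and Heinz (see \cite{Heinz}).

\begin{lem}\label{strict}
No affine function $L\ge\psi$ on $\cP$ coincides with $\psi$ on a nondegenerate
segment.
\end{lem}

\begin{proof}
STEP 1. \textit{Periodic approximation.}

For even $m$, give the $m\times m$ torus the weights of the edges from $x$ to $x+e_1$
and $x+e_2$, for $x\in[0,m)^2$. We claim that, for each $\beta$,
\begin{equation}\label{torus}
m^{-2}\log T_m(\beta)\to R(\beta):=\max_{\rho\in\cP}\big(\psi(\rho)+\beta\cdot\rho\big)
\quad\text{in probability.}
\end{equation}

For the upper bound, restrict the tilings of the torus to $Q_m$. By compactness,
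finitely many neighborhoods as in Lemma \ref{upper} contain all the height functions
on $Q_m$ once $m$ is large. In the neighborhood of $f$, the slope is
$\int\nabla f+O(\tau)$. Since $\int(\psi(\nabla f)+\beta\cdot\nabla f)\le R(\beta)$, the
upper bound follows.

For the lower bound, fix an interior $\rho$, and choose $\rho'\in\frac4m\Z^2$ within
$O(1/m)$ of it. Let $r$ be a large constant. Given a height function counted by
$Z_{Q_{m-r}}(\rho,10)$, place a copy of it on $mj+Q_{m-r}$ for each $j\in\Z^2$, raised
by $m\rho'\cdot j$. Glue the copies with $f=\rho'\cdot x$ as in Lemma \ref{glue}, using
the largest extension. The result is a tiling of the torus of slope $\rho'$. By Lemma
\ref{local}(a), $m^{-2}\log T_m(\beta)\ge\psi(\rho)+\beta\cdot\rho-o(1)$ in
probability. This proves \eqref{torus}.

Hence there are a realization of the weights and a sequence of values of $m$ along
which the convex functions $R_m$ of Lemma \ref{KOS} converge to $R$ at all rational
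$\beta$, and so everywhere. Their Legendre transforms $R_m^*$ then converge to
$R^*=-\psi$, locally uniformly in the interior of $\cP$
\cite[Theorems 7.17 and 11.34]{RW}.

\medskip
STEP 2. \textit{Excluding a segment.}

Suppose that $\sigma=L-\psi\ge0$ vanishes on a segment. Choose affine coordinates
$(p,q)$ in which $\cP$ contains $[-2,2]\times[0,2]$, and $\sigma(p,0)=0$ for $|p|\le2$.
By convexity, $0\le\sigma\le Mq$ on this rectangle for some $M$. The convex functions
$\sigma_m=L+R_m^*$ satisfy $\partial_p^2\sigma_m\cdot\partial_q^2\sigma_m\ge c$ at all
but finitely many interior points, where $c>0$ does not depend on $m$.

Fix $\eta\in(0,\frac12)$, and choose $m$ with $|\sigma_m-\sigma|\le\eta$ on
$[-\frac32,\frac32]\times[\frac\eta2,\frac32]$. On this rectangle
$-\eta\le\sigma_m\le Mq+\eta$. Bounding first derivatives by difference quotients, we
get
\[
\int_{-1}^1\partial_p^2\sigma_m\,dp\le Cq,\qquad
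\int_\eta^1\partial_q^2\sigma_m\,dq\le C
\]
for almost all $q\in[\eta,1]$ and $p\in[-1,1]$, respectively, where $C$ depends only on
$M$. The Cauchy--Schwarz inequality on $[-1,1]\times[\eta,1]$ gives
\[
2\sqrt c\,\log\frac1\eta=\iint\frac{\sqrt c}{q}\le
\Big(\iint\frac{\partial_p^2\sigma_m}{q^2}\Big)^{1/2}
\Big(\iint\partial_q^2\sigma_m\Big)^{1/2}\le C\sqrt{2\log\frac1\eta}.
\]
This is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shape}]
Let $\mathcal A$ be the compact convex set of profiles on $\Diamond$ that agree with
$f_*$ on the boundary. The functional $\cE$ attains its maximum on $\mathcal A$. If
$f_*$ is linear, then $f_*$ is a maximizer by Jensen's inequality.

\medskip
STEP 1. \textit{The maximizer is unique.}

Let $f_1,f_2$ be maximizers. Then so is $f=(f_1+f_2)/2$, and $\psi$ is affine on the
segment $[\nabla f_1(x),\nabla f_2(x)]$ for almost every $x$. Put
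$f_\theta=(1-\theta)f+\theta f_*$. The quotients
$(\psi(\nabla f_\theta)-\psi(\nabla f))/\theta$ are bounded below, they increase as
$\theta\downarrow0$, and their integrals are nonpositive. So they have a finite limit
almost everywhere.

In both cases, $\nabla f_*(x)$ is an interior slope for $x$ in the interior of
$\Diamond$. A concave function with a finite directional derivative toward an interior
point has a supporting affine function \cite[Theorem 23.3]{Rock}. Thus, for almost
every $x$, some affine $L\ge\psi$ touches $\psi$ at $\nabla f(x)$, and hence along the
whole segment. By Lemma \ref{strict}, $\nabla f_1=\nabla f_2$ almost everywhere, so
$f_1=f_2$.

\medskip
STEP 2. \textit{For every $\eps>0$, whp the partition function of $h^N$ is at least
$\exp(N^2(\cE(f)-\eps))$.}

By concavity, $\cE(f_\theta)\ge\cE(f)-O(\theta)$. Fix small $\theta,\kappa>0$. There is
$\eta>0$ such that
\[
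|f_\theta(x)-f_\theta(y)|\le(2-\eta)\|x-y\|\qquad
\text{for }x\in(1-\kappa)\Diamond,\ y\in\Diamond.
\]
For $f_*=x_2^2-x_1^2$, this follows from
$|f_*(x)-f_*(y)|\le(|x|_1+|y|_1)\|x-y\|$, and in the linear case it is clear.

Put $\delta=\eta\kappa/10$, and take $\lambda$ small. For each cell
$C\subset(1-\kappa)\Diamond$ that is $\delta$-good for $f_\theta$, the slope $\rho_C$ is
interior. Place a square $Q$ of side $(1-\kappa)\lambda N+O(1)$ in the middle of $NC$,
and choose on it any height function counted by $Z_Q(\rho_C,10)$. For large $N$, Lemma
\ref{glue} applies with $A=S_N$, the function $Nf_\theta(x/N)$, $r=\kappa\lambda N/3$
and $a=\delta\lambda N+10$. By Lemma \ref{local}(a), \eqref{xi} and \eqref{good}, whp the
logarithm of the partition function is at least $N^2(\cE(f_\theta)-O(\kappa))$.

\medskip
STEP 3. \textit{Conclusion.}

Fix $\zeta>0$. The profiles in $\mathcal A$ at uniform distance at least $\zeta$ from
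$f$ form a compact set, on which $\cE\le\cE(f)-3\eps$ for some $\eps>0$. Cover this set
by finitely many neighborhoods given by Lemma \ref{upper}. By the Arzel\`a--Ascoli
theorem, for large $N$ these neighborhoods contain every height function with the
prescribed boundary values whose rescaling is at distance at least $2\zeta$ from $f$.
Whp, their total weight is $O(\exp(N^2(\cE(f)-2\eps)))$. By Step 2, this is a vanishing
fraction of the partition function.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

The passage from planar solutions to general initial data is the standard argument for
monotone growth models (see \cite{Rez,Zhang}). The planar solutions themselves come from
Theorem \ref{minimax}.

\medskip
\textbf{Outline of the proof:}
\begin{itemize}
\item For each rational interior slope $\rho$, we construct a shuffled surface that stays
close to the moving plane $\rho\cdot x+t\,v(\rho)$.
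\item We compare any limit of $h^N$ with these planes.
\item We deduce that the limit is the viscosity solution.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
One shuffle changes a height by at most $6$. Together with Lemma \ref{ext}(a), this
shows that all rescaled height processes are uniformly Lipschitz in space and time, up
to errors $O(1/N)$.

\medskip
STEP 1. \textit{Planar solutions.}

Fix a rational interior slope $\rho$ and a positive integer $L$. Given the weights, let
$k^N_0$ be Gibbs in $B_{2LN-1}$, and equal elsewhere to a fixed height function within
$5$ of $\rho\cdot x$. Shuffle it with the same coins as $h^N$. By Proposition
\ref{shape},
\[N^{-1}\sup_x|k_0^N(x)-\rho\cdot x|\to0\quad\text{in probability.}\]

Let $t>0$ and $|x|_1+t<2L$. Choose $y\in V_0$ and an even integer $n$ with $y=Nx+O(1)$
and $n=Nt+O(1)$. For large $N$, the function $k_0^N$ is Gibbs in $y+B_{n-1}$. Apply
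Theorem \ref{minimax}, translated by $y$, conditionally on the weights. It shows that
$k^N_n(y)$ has the law of
\[
\max_\gamma\min_{z\in\gamma}\big(k_0^N(y+z)-g_0(z)\big),
\]
where $g_0$ is an Aztec height function of order $n$ for the translated weights. These
weights have the law of $w_0$. Hence, by Proposition \ref{shape},
\[
k_0^N(y+z)-g_0(z)=\rho\cdot y+n\big(\rho\cdot z/n-\g(z/n)\big)+o(N)
\]
in probability, uniformly for $z\in B_n$. Every king path in $B_n$ is a continuous path
in $n\Diamond$, and every continuous path in $n\Diamond$ can be followed within bounded
distance by a king path in $B_n$. Since $\g$ is Lipschitz, \eqref{speed} gives
\begin{equation}\label{plane}
N^{-1}k^N_{\lfloor Nt\rfloor}(\lfloor Nx\rfloor)\to\rho\cdot x+t\,v(\rho)
\end{equation}
in probability. By the Lipschitz bounds, the convergence is uniform on
$\{|x|_1+t\le L,\ t\ge0\}$.

\medskip
STEP 2. \textit{Comparison with planes.}

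There are countably many pairs $(\rho,L)$. So every sequence of values of $N$ has a
subsequence along which the initial data converge almost surely, and the uniform
convergence in \eqref{plane} holds almost surely for all these pairs. Fix an outcome in
this almost sure event. It suffices to show that every locally uniform limit point $u$ of
the rescaled processes $h^N$ is a viscosity solution of \eqref{HJ}. Indeed, limit points
exist by the Arzel\`a--Ascoli theorem, they are Lipschitz and start from $u_0$, and Lemma
\ref{unique} then identifies them.

Apply Lemma \ref{compare} to $h^N$ and $k^N$, with $L$ large, and let $N\to\infty$. For
every rational interior $\rho$ and all $0<r\le t$, we obtain
\begin{equation}\label{cmp}
\min_{|z|_1\le r}\big(u(x+z,t-r)-\rho\cdot z\big)\le u(x,t)-r\,v(\rho)
\le\max_{|z|_1\le r}\big(u(x+z,t-r)-\rho\cdot z\big).
\end{equation}
Since $v$ is continuous, \eqref{cmp} extends to all $\rho\in\cP$.

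\medskip
STEP 3. \textit{The viscosity inequalities.}

Suppose that $u-\varphi$ has a local maximum at $(x,t)$, where $\varphi$ is smooth and
$t>0$. Put $\rho=\nabla\varphi(x,t)$ and $q=\partial_t\varphi(x,t)$. Since $u(\cdot,t)$ is
a profile, $\rho\in\cP$. As $r\to0$, we have
\[
u(x+z,t-r)-\rho\cdot z\le u(x,t)-qr+o(r)\qquad\text{for }|z|_1\le r.
\]
The second inequality in \eqref{cmp} gives $-r\,v(\rho)\le-qr+o(r)$, that is,
$q\le v(\rho)$. At a local minimum, the first inequality in \eqref{cmp} gives
$q\ge v(\rho)$ in the same way. Thus $u$ is a viscosity solution of \eqref{HJ}, which
finishes the proof.
\end{proof}

\end{document}
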